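\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ea}{\mathsf{a}}
\newcommand{\eb}{\mathsf{b}}
\newcommand{\tp}[1]{{}^{t}#1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
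\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On the exterior square $L$-function of $GL_n$ twisted by $GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\sigma$ be cuspidal automorphic representations of $\GL_n$ and $\GL_2$ over a number field. We impose a local condition, which holds for example when $\sigma$ comes from a Maass form of level one. For $n\le 9$ we prove that $L(s,\wedge^2\pi\otimes\sigma)$ has a meromorphic continuation and satisfies the functional equation with the Galois $\varepsilon$-factor. The cases $n=8$ and $n=9$ lie beyond the Langlands--Shahidi method. For arbitrary $n$ we prove the same result whenever $\sigma$ has a base change to every extension of degree at most $n/2$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $k$ be a number field with ad\`ele ring $\A$. Let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of $\GL_n(\A)$, $n\ge2$, and of $\GL_2(\A)$, and let $\omega$ be the central character of $\sigma$. The local Langlands correspondence defines the Galois factors $L(s,\wedge^2\pi_v\otimes\sigma_v)$ and $\varepsilon(s,\wedge^2\pi_v\otimes\sigma_v,\psi_v)$. We write $L(s,\wedge^2\pi\otimes\sigma)$ and $\varepsilon(s,\wedge^2\pi\otimes\sigma)$ for their products over all places. We shall assume:
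\begin{itemize}
\item[(H)] if $\sigma_v$ is not a principal series representation, then $v$ is finite and $\pi_v$ and $\omega_v$ are unramified.
\end{itemize}
Over $\Q$ this holds for every Maass newform of weight zero and trivial character whose level is prime to the conductor of $\pi$. If $\sigma$ is a principal series at every place, it puts no restriction on $\pi$. Our main result is the following.

\begin{theorem}\label{mainthm}
Suppose that $n\le 9$ and that {\rm (H)} holds. Then $L(s,\wedge^2\pi\otimes\sigma)$ extends to a meromorphic function on $\C$, and
\begin{equation}\label{maineqn}
L(s,\wedge^2\pi\otimes\sigma)=\varepsilon(s,\wedge^2\pi\otimes\sigma)\,L(1-s,\wedge^2\tilde\pi\otimes\tilde\sigma).
\end{equation}
\end{theorem}

Let $K/k$ be a finite extension. By a \emph{base change} of $\sigma$ to $K$ we mean a representation $\sigma_K$ of $\GL_2(\A_K)$, either cuspidal or the isobaric sum of two unitary Hecke characters, whose parameter at every place is the restriction of that of $\sigma$. Such a base change exists when $[K:k]\le4$ (Proposition \ref{bcprop}). Theorem \ref{mainthm} is therefore a consequence of the next theorem.

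\begin{theorem}\label{generalthm}
Let $n$ be arbitrary. Suppose that {\rm (H)} holds and that $\sigma$ has a base change to every extension of $k$ of degree at most $n/2$. Then the conclusions of Theorem \ref{mainthm} hold.
\end{theorem}

The untwisted exterior square $L$-function is well understood. It can be studied by the Langlands--Shahidi method \cite{Sha90}, or by the integrals of Jacquet--Shalika \cite{JS90} and Bump--Friedberg \cite{BF90}; see \cite{JY26} for its poles. Cogdell, Shahidi and Tsai \cite{CST17} identified the Langlands--Shahidi $\varepsilon$-factors with the Galois ones, and Raghunathan \cite{Rag26} has done the same for the Jacquet--Shalika $\varepsilon$-factors. A principal reason for wanting these identities is the conjectured automorphy of $\wedge^2\pi$. To approach it through the converse theorem \cite{CPS94}, one needs the functional equation, with exactly the Galois factors, after twisting by cusp forms on $\GL_m$.

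Already for $m=2$ the Langlands--Shahidi method stops at $n=7$. It uses a Levi subgroup of type $A_{n-1}\times A_1$ in a group of type $E_{n+1}$ \cite{Sha88}. For work on integral representations when $n=4$, see \cite{CG26}. The cases $n=8$ and $n=9$ of Theorem \ref{mainthm} concern $L$-functions of degrees $56$ and $72$, which would correspond to the affine and hyperbolic Kac--Moody groups $E_9$ and $E_{10}$.

We do not prove that $\wedge^2\pi$ is automorphic, and we do not determine the poles of $L(s,\wedge^2\pi\otimes\sigma)$. For $n\ge10$ and general $\sigma$, Theorem \ref{generalthm} is conditional on non-solvable base change for $\GL_2$.

\subsection{Organisation of the paper and the main ideas}
If $\sigma$ were an isobaric sum $\chi_1\boxplus\chi_2$, our $L$-function would be represented by a product of two Bump--Friedberg integrals. For cuspidal $\sigma$ we can still choose $\chi_{1,v}$ and $\chi_{2,v}$ place by place. The unfolded integrals then make sense, but the periods do not, because $\chi_1$ and $\chi_2$ are not trivial on $k^\times$.

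We therefore average the product of the two unfolded integrals over $\pi$ by the Kuznetsov formula, and undo both unfoldings at once on the geometric side. The $j$-th step would normally use two Poisson summations, one for each integral. We show that the two together can be replaced by the Voronoi formula for $\sigma$ over an \'etale algebra of degree $\lfloor j/2\rfloor$. This is where base change enters.

Section \ref{secprelim} collects known results, and Section \ref{secbc} treats base change. Section \ref{secgeom} describes the orbits that occur. Sections \ref{secchains} and \ref{secaux} construct the local data. The data of Section \ref{secaux} remove all singular terms, and they produce the Galois $\gamma$-factor by a direct calculation. In Section \ref{secglobal} we prove the summation formula and isolate $\pi$. We then identify the remaining local factors by comparing two global functional equations and using a density argument, as in \cite{Rag26}.

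Several ideas come from earlier work. Functional equations are derived from the Kuznetsov formula in \cite{Her12} and \cite{Sak19}, and successive partial Fourier transforms of Kloosterman integrals go back to Jacquet \cite{Jac03}. Our double cosets are those of Guo \cite{Guo96}. The Weil representation acts on orbital integrals in Zhang's work \cite{Zha14,Zha21}. The device of replacing the parameter of an Eisenstein series by the Satake parameters of a cusp form is Ikeda's \cite{Ike01}. The test functions of Section \ref{secaux} are modelled on Flicker's regular functions \cite{Fli90}.

\section{Preliminaries}\label{secprelim}

\subsection{Notation}\label{subsecnot}
We write $F$ for a completion of $k$, and $\cO$ for its ring of integers when $F$ is $p$-adic. Let $G_j=\GL_j$, with upper unipotent subgroup $N_j$ and diagonal torus $T_j$. We embed $G_{j-1}$ in the upper left corner of $G_j$, and put $G=G_n$ and $N=N_n$. The standard maximal compact subgroup of $G$ is $\bK$. We set $\delta(t)=\prod_i|t_i|^{n+1-2i}$ and $g^\iota=\tp{g}^{-1}$, and $f^\iota(g)=f(g^\iota)$ for a function $f$.

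Fix a non-trivial character $\psi$ of $\A/k$, and use it to define the usual generic character of $N_j$. Vector spaces and unipotent groups carry products of self-dual measures. Reductive groups over $p$-adic fields carry measures giving volume one to their integral points. We write $\|\cdot\|$ for a height on the ad\`elic points of an affine variety.

Let $R\subset H$ be reductive groups with $H^1(F,R)=1$, let $Z$ be a smooth $R$-variety, and let $\theta$ be a quasi-character of $H(F)$. Integration along the fibres of $Z\times H\to Z\times^RH$ is surjective on Schwartz functions (see \cite[Appendix B]{AG09} for archimedean $F$). Hence every Schwartz function $\Phi$ on $(Z\times^RH)(F)$ can be written as
\begin{equation}\label{descenteqn}
\Phi(zh)\theta(h)=\int_{R(F)}\Xi(zm,m^{-1}h)\theta(m)\,dm\qquad(z\in Z(F),\ h\in H(F))
\end{equation}
with $\Xi$ a Schwartz function. We call $\int_{H(F)}\Xi(\cdot,h)\,dh$ a \emph{descent} of $\Phi$ to $Z$. It has the same $\theta$-orbital integrals as $\Phi$.

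\subsection{The Galois and Langlands--Shahidi factors}
All $L$-, $\varepsilon$- and $\gamma$-factors below are the Galois ones. We need the following case of the functional equation.

\begin{theorem}\label{abelianthm}
For a Hecke character $\eta$, the function $L(s,\wedge^2\pi\otimes\eta)$ is meromorphic and equals $\varepsilon(s,\wedge^2\pi\otimes\eta)L(1-s,\wedge^2\tilde\pi\otimes\eta^{-1})$.
\end{theorem}

This is Shahidi's functional equation \cite{Sha90} for ${\rm GSpin}_{2n}$. Its local factors are identified in \cite{Sha85} at the infinite places, and in \cite{CST17} and \cite{She} at the finite places.

\subsection{The Bump--Friedberg integrals}
Let $e_1,\dots,e_j$ be the standard basis of the space of row vectors of length $j$. Let $A_j$ be the span of the $e_i$ with $i\equiv j\pmod 2$, and let $B_j$ be the span of the others. Thus $B_j=A_{j-1}$ and $A_j=B_{j-1}\oplus\langle e_j\rangle$. Put $H_j=\GL(A_j)\times\GL(B_j)\subset G_j$. We denote the two blocks of $h\in H_j$ by $h_A,h_B$, and also by $h_{\rm o},h_{\rm e}$ according as their indices are odd or even. For a quasi-character $\chi$ of $F^\times$ and $0\le j\le n$, set
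\begin{gather*}
\theta_{j,\chi}(h)=\chi(\det h_{\rm e})\,|\det h|^{(n-j)/2}\,|\det h_{\rm o}/\det h_{\rm e}|^{\epsilon_j/2},\\
\theta^*_{j,\chi}(h)=\theta_{j,\chi}(h)\,|\det h_A|^{-1},
\end{gather*}
where $\epsilon_j\in\{0,1\}$ is the parity of $j$. With $\chi'=\chi^{-1}|\cdot|$ we have
\begin{equation}\label{thetaeqn}
\theta_{j,\chi}|_{H_{j-1}}=\theta^*_{j-1,\chi},\qquad \theta^*_{n,\chi}(h^\iota)=\theta_{n,\chi'}(h).
\end{equation}
Let $F=k_v$. For a $\bK$-finite $W\in\mathcal W(\pi_v,\overline\psi)$ and a Schwartz function $\phi$ on $A_n(F)$, put
\[
Z(s,W,\phi,\chi)=\int_{N\cap H_n\backslash H_n}W(h)\phi(e_nh)\theta_{n,\chi}(h)|\det h|^s\,dh.
\]

\begin{proposition}\label{bfprop}
\begin{enumerate}
\item The integral converges for ${\rm Re}(s)\gg0$. It is meromorphic in $(s,\chi)$, and no component of its polar divisor is independent of $s$. For each $\chi$, it is not identically zero in $s$ for some $W$ and $\phi$.
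\item For unramified data it equals $L(s+\frac12,\pi_v)L(2s,\wedge^2\pi_v\otimes\chi)$.
\end{enumerate}
\end{proposition}

These facts are standard \cite{BF90}. The expansion of Whittaker functions in \cite[\S4]{JS90} writes the integral as a finite sum of Tate integrals in the variables $t_1/t_2,\dots,t_{n-1}/t_n,t_n$, and $s$ occurs in the exponent of each variable. For non-vanishing, take $W$ with small support on the mirabolic subgroup, let $\phi$ concentrate at $e_n$, and approximate $W$ by $\bK$-finite vectors. Part (2) follows from the Casselman--Shalika formula and the identity for Schur polynomials \cite[I.5]{Mac95}
\[
\sum_m u^{m_1-m_2+m_3-\cdots}s_m(x)=\prod_i(1-ux_i)^{-1}\prod_{i<l}(1-x_ix_l)^{-1}.
\]

\subsection{The Voronoi formula}\label{subsecvor}
Let $\bw=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Over an \'etale algebra $E$ we take Kirillov models with respect to $\psi\circ\Tr$, and smooth vectors at the infinite places.

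Suppose that $E$ is \'etale over $F$ and that the principal series $\pi(\mu_1,\mu_2)$ of $\GL_2(E)$ is irreducible. For a Schwartz function $\varphi$ on $E^2$, the function
\begin{equation}\label{weileqn}
\xi_\varphi(\beta)=\mu_2(\beta)|\beta|_E^{1/2}\int_{E^\times}\varphi(t,\beta/t)\,\mu_1\mu_2^{-1}(t)\,d^\times t
\end{equation}
belongs to its Kirillov model. Moreover $\bw\xi_\varphi=\xi_{\varphi^\sharp}$, where
\[
\varphi^\sharp(p_2,p_1)=\int_{E^2}\varphi(x_1,x_2)\psi(\Tr(x_1p_1+x_2p_2))\,dx_1\,dx_2
\]
and the measure is self-dual for the trace form \cite[\S\S1,3,5,6]{JL70}.

\begin{lemma}\label{vorlemma}
Let $E$ be \'etale over $k$ and let $\tau$ be a representation of $\GL_2(\A_E)$. Suppose that over each field factor of $E$ it is cuspidal, or equal to $\mu_1\boxplus\mu_2$ with $\mu_1/\mu_2$ unitary. Let $\xi=\prod_v\xi_v$ lie in its Kirillov model, where $v$ runs over the places of $k$. If $\xi_v$ and $\bw\xi_v$ have compact support in $E_v^\times$ for one finite $v$, then
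\[
\sum_{\beta\in E^\times}\xi(\beta)=\sum_{\beta\in E^\times}(\bw\xi)(\beta).
\]
\end{lemma}

\begin{proof}
The representation $\tau$ has a globally generic automorphic realisation. For $\mu_1\boxplus\mu_2$ it is given by the Eisenstein series multiplied by its normalising $L$-function. A compactly supported Kirillov function has trivial image in the Jacquet module. So the forms attached to $\xi$ and $\bw\xi$ have no degenerate Fourier coefficients at the identity. The two sums are then the values of one automorphic form at $1$ and at $\bw$.
\end{proof}

\section{Base change in degree at most four}\label{secbc}

The following proposition combines the arguments of Langlands \cite{Lan80} and Tunnell \cite{Tun81} with the exterior square lift of $\GL_4$ \cite{Kim03,Hen09}. We give the proof because we need compatibility at every place. Local parameters are viewed as semisimple representations of $W_F$ or $W_F\times{\rm SU}(2)$. We use cyclic base change and automorphic induction freely \cite{AC89,Hen12}.

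\begin{proposition}\label{bcprop}
If $[K:k]\le4$, then $\sigma$ has a base change to $K$.
\end{proposition}

\begin{proof}
Degrees two and three are known \cite{Lan80,JPSS81}; see also \cite{Wan26} for the local compatibility in degree three. Towers of such extensions are therefore covered. So let $K$ be quartic, with Galois closure $M$ of group $A_4$ or $S_4$. Let $k'$ be the fixed field of $A_4$, and let $L$ be a cubic subfield of $M$.

Suppose that $\sigma_M$ is not cuspidal. A cuspidal representation of $\GL_3$ remains cuspidal in a quadratic extension, so either $\Sym^2\sigma$ is not cuspidal or $\Sym^2\sigma_{k'}$ has a cubic self-twist. Then $\sigma$ comes from a dihedral, tetrahedral or octahedral representation of the Weil group \cite{KS02}, and $\sigma_K$ exists by \cite{Lan80,Tun81}. From now on let $\sigma_M$ be cuspidal.

\emph{The group $A_4$.} Fix a finite place $v_0$ which splits in $M$. Fix four characters of $\cO_{v_0}^\times$ whose six pairwise products are distinct. Let $\chi$ be any Hecke character of $K$ with these restrictions at the four places above $v_0$, and put $\rho=\Ind_K^k\chi$.

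The restriction $\rho_L$ is irreducible and is induced along a biquadratic extension. So it corresponds to a cuspidal representation, which descends to a cuspidal $\Pi$ over $k$. After a cubic twist, $\Pi$ has central character $\det\rho$. The representation $\wedge^2\rho_L$ is a sum of three distinct conjugate irreducible monomial representations of dimension two. Hence $\wedge^2\Pi$ is automorphically induced from any one of them, and it corresponds to $\wedge^2\rho$ at all places.

Let $\rho_v'$ be the parameter of $\Pi_v$. Its character agrees with that of $\rho$ on elements which act trivially on $L$. For any other element $g$, the eigenvalues of $\rho(g)$ have the form $a,b,b\zeta,b\zeta^2$, with $\zeta$ a primitive cube root of unity. Now $\rho'_v(g)$ and $\rho(g)$ have equal determinants and conjugate exterior squares. The isogeny ${\rm SL}_4\to{\rm SO}_6$ shows that $\rho_v'(g)$ is conjugate to a scalar multiple of $\rho(g)^{\pm1}$. So its eigenvalues have the form $a',b',b'\zeta,b'\zeta^2$. Comparing the images of $g^3$ gives $b'^3=b^3$, and comparing determinants gives $a'=a$. Thus $\Pi$ corresponds to $\rho$ everywhere.

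It follows that the $\chi$-twist of the candidate for $\sigma_K$ has the $L$-function and $\varepsilon$-factor of $\sigma\times\Pi$. This $L$-function is entire and bounded in vertical strips. The converse theorem \cite{JL70,CPS94} gives an automorphic $\Sigma$ with the required components away from $v_0$. Its base change to $M$ is $\sigma_M$. Hence $\Sigma$ is cuspidal, and it has the required components above $v_0$ as well.

\emph{The group $S_4$.} By the previous case $\sigma_{Kk'}$ exists. So does $\sigma_{KL}$, because $KL/L$ has a quadratic subextension. Let $\Sigma$ be a descent of $\sigma_{Kk'}$ to $K$. Both $\Sigma_{KL}$ and $\sigma_{KL}$ lift to $\sigma_M$. After twisting $\Sigma$ by the character of $Kk'/K$ if necessary, they are equal. Every element of ${\rm Gal}(M/K)\cong S_3$ fixes $Kk'$ or a conjugate of $KL$. So the local parameters of $\Sigma$ have the required characters.
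\end{proof}

\section{The orbits}\label{secgeom}

\subsection{Regular points}
In this subsection $F$ may also be $k$. Let $Y_j$ and $Y_j^*$ both denote the variety $G_j\times A_j\times A_j$. We let $h=(h_1,h_2)\in H_j^2$ act on them by
\begin{align*}
(y,x_1,x_2)h&=(h_1^{-1}yh_2^\iota,\ x_1h_1,\ x_2h_2)&&\text{on }Y_j,\\
(y,p_1,p_2)h&=(h_1^{-1}yh_2^\iota,\ p_1h_1^\iota,\ p_2h_2^\iota)&&\text{on }Y_j^*.
\end{align*}
For $j=0$ they are points. The map $\iota(y,p_1,p_2)=(y^\iota,p_1,p_2)$ identifies $Y_j^*$ with $Y_j$, and $\iota(zh)=\iota(z)h^\iota$. We call a point \emph{symmetric} if $y=\tp{y}$ and its two vectors are equal.

Write $y=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with respect to $A_j\oplus B_j$. We call $y$ \emph{regular} if $a$ and $d$ are invertible and
\[
\Lambda=1-bd^{-1}ca^{-1}
\]
has distinct eigenvalues, none of which is $1$ when $j$ is even. Let $E$ be the quotient of $F[X]$ by the characteristic polynomial of $\Lambda$, and let $\lambda\in E$ be the image of $X$. For even $j$ put $K=E$. For odd $j$ we have $E=K\times F$, with $\lambda=1$ on the second factor. In both cases
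\[
[K:F]=\lfloor j/2\rfloor .
\]
For a point of $Y_j$ or of $Y_j^*$ above $y$, define $\beta\in E$ by
\[
x_1\Lambda^ia\,\tp{x_2}=\Tr(\beta\lambda^i),\qquad\text{respectively}\qquad p_2a^{-1}\Lambda^i\,\tp{p_1}=\Tr(\beta\lambda^i),
\]
for all $i$. The point is \emph{regular} if $\beta\in E^\times$. The first block of $y^{-1}$ is $(\Lambda a)^{-1}$. Hence $\Lambda^{-1}$ extends to a regular function on $G_j$, with determinant $\det a\det d/\det y$. It also follows that $\iota$ acts by
\begin{equation}\label{iotaeqn}
(\lambda,\ \beta,\ \det a,\ \det d)\longmapsto\Big(\lambda,\ \frac\beta\lambda,\ \frac1{\det a\det\Lambda},\ \frac1{\det d\det\Lambda}\Big).
\end{equation}

Given $(E,\lambda)$, choose bases identifying $A_j$ with $E$ and $B_j$ with $K$. Let $y_\lambda$ be the symmetric bilinear form with blocks
\[
a(x,x')=\Tr_E(xx'),\quad b(x,u)=\Tr_K(xu),\quad d(u,u')=\Tr_K\big(uu'/(1-\lambda)\big).
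\]
Its matrix $\Lambda$ is multiplication by $\lambda$. We regard $E^\times$ as a subgroup of $H_j$. On $Y_j^*$ we identify a vector $p$ with the element of $E$ for which $x\,\tp{p}=\Tr(xp)$ for all $x$.

\begin{lemma}\label{orbitlemma}
The orbit of $y_\lambda$ in $G_j$ is closed, and its stabiliser is $\{(t,t^{-1}):t\in E^\times\}$. The group $H_j^2(F)$ acts freely on the regular points of $Y_j(F)$ and of $Y_j^*(F)$. The orbits are classified by $(E,\lambda,\beta)$, and they contain the symmetric points
\begin{equation}\label{symmeqn}
(y_\lambda,1,\beta)(1,\beta^{-1})\in Y_j,\qquad (y_\lambda,\beta,1)(1,\beta^{-1})\in Y_j^*.
\end{equation}
Two symmetric points of a regular orbit differ by an element $(h,h)$.
\end{lemma}

\begin{proof}
Use $h_2$ to make $a$ and $d$ identity matrices. The remaining group acts on $(b,c)$ by conjugation, and $bc=1-\Lambda$ has distinct eigenvalues and rank $\dim B_j$. Such a pair is determined by the characteristic polynomial of $bc$, and its stabiliser is $E^\times$. So the orbit is a fibre of the characteristic polynomial of $\Lambda^{-1}$, and is closed. The stabiliser acts simply transitively on the pairs of vectors with a given product $\beta\in E^\times$. The points \eqref{symmeqn} are symmetric by inspection. Finally, if $z$ and $z(h_1,h_2)$ are symmetric, then $z(h_1,h_2)=z(h_2,h_1)$, so $h_1=h_2$.
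\end{proof}

\begin{lemma}\label{convlemma}
Let $\Phi$ be a Schwartz function on $Y_j(\A)$ or $Y_j^*(\A)$, and let $C>0$. Let $z$ run over the points \eqref{symmeqn}, formed with bases of powers of $\lambda$, one for each regular $k$-orbit. Then
\[
\sum_z\int_{H_j^2(\A)}|\Phi(zh)|\,\|h\|^C\,dh<\infty .
\]
\end{lemma}

\begin{proof}
We treat $Y_j$; the other case is the same after applying $\iota$. The functions $\Tr\Lambda^{-i}$ and $x_1\Lambda^{-i}a\,\tp{x_2}$, $0\le i\le j$, define an invariant morphism $q$ on all of $Y_j$. The regular locus is defined by $\Delta(q)\ne0$ for a polynomial $\Delta$. On this locus $z$ and $h$ are regular functions of $zh$. For rational $z$ the numbers $\Delta(q(z))^{\pm1}$ have the same height. Hence $\|z\|$ and $\|h\|$ are bounded by a fixed power of $\|zh\|$, and the lemma follows.
\end{proof}

\subsection{Passing from $j$ to $j-1$}
For a row vector $p$ of length $j-1$, put $u(p)=\left(\begin{smallmatrix}1&\tp{p}\\0&1\end{smallmatrix}\right)\in N_j$. For $\alpha\ne0$ define
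\[
d_\alpha:Y_{j-1}^*\to Y_j,\qquad (y,p_1,p_2)\mapsto\big(u(p_1)\diag(y,\alpha)\,\tp{u(p_2)},\ e_j,\ e_j\big).
\]
This map is $H_{j-1}^2$-equivariant and preserves symmetric points. The stabiliser of $e_j$ in $H_j$ is $H_{j-1}\ltimes u(B_{j-1})$. Therefore $d_\alpha$ induces an isomorphism
\begin{equation}\label{induceeqn}
Y_{j-1}^*\times^{H_{j-1}^2}H_j^2\ \cong\ \{(y,x_1,x_2)\in Y_j:\ x_1y\,\tp{x_2}=\alpha\}.
\end{equation}
In the next lemma, stars mark the blocks of $z^*$.

\begin{lemma}\label{qlemma}
Let $z=d_\alpha(z^*)$ be regular, with invariants $(\lambda,\beta)$. Then
\begin{equation}\label{deteqn}
\alpha=\Tr\beta,\qquad \det d^*=\alpha^{-1}\det a,\qquad \det a^*=\alpha^{-1}\Tr(\lambda\beta)\det d .
\end{equation}
Put $s^*=a^*-b^*(d^*)^{-1}c^*$ and
\[
Q(X)=\Tr\frac{\lambda\beta}{\lambda-X},\qquad Q^*(X)=\frac1{\alpha X}+p_2(Xa^*-s^*)^{-1}\,\tp{p_1}.
\]
Then $X(1-X)Q(X)Q^*(X)=1$. If $z^*$ is regular, with invariants $(\lambda^*,\beta^*)$, then $Q^*(X)=1/(\alpha X)+\Tr\big(\beta^*/(X-\lambda^*)\big)$.
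\end{lemma}

\begin{proof}
The matrix of $z^*$ is the Schur complement of the entry $\alpha$ in the matrix of $z$. Hence $\det a=\alpha\det d^*$ and
\[
a^*=d-\alpha^{-1}c\,\tp{x_2}\,x_1b,\quad s^*=d-ca^{-1}b,\quad \tp{p_1}=\alpha^{-1}c\,\tp{x_2},\quad p_2=\alpha^{-1}x_1b .
\]
Since $x_1bd^{-1}c\,\tp{x_2}=\alpha-\Tr(\lambda\beta)$, this gives \eqref{deteqn}. Now put
\[
R=\alpha^{-1}x_1b(Xd-s^*)^{-1}c\,\tp{x_2}=\alpha^{-1}\Tr\frac{\beta(1-\lambda)}{X-\lambda}.
\]
Then $1-XR=\alpha^{-1}(1-X)Q$. The formula for the inverse of a rank one perturbation gives
\[
Q^*=\frac1{\alpha X}+\frac{R}{\alpha(1-XR)}=\frac1{\alpha X(1-XR)}.
\]
The last assertion holds because $s^*=\Lambda^*a^*$.
\end{proof}

\section{Chains of orbital integrals}\label{secchains}

In this section and the next we work over $F=k_v$ and drop the index $v$. Let $\chi_1,\chi_2$ be quasi-characters with $\chi_1\chi_2=\omega$. Put $\theta_j(h_1,h_2)=\theta_{j,\chi_1}(h_1)\theta_{j,\chi_2}(h_2)$, and define $\theta_j^*$ likewise. For $(E,\lambda)$ as above, let $\tau_E$ be the representation of $\GL_2(E)$ which is the local base change of $\sigma$ over $K$, and which is $\pi(1,1)$ over the extra factor $F$ when $j$ is odd.

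\begin{definition}\label{chaindef}
A \emph{chain} for $(\sigma,\chi_1,\chi_2)$ consists of functions $O_j$ $(0\le j\le n)$ and $O_j^*$ $(0\le j<n)$ on the regular points of $Y_j(F)$ and $Y_j^*(F)$. They depend on parameters $\alpha_{j+1},\dots,\alpha_n\in F^\times$, and satisfy $O_0=O_0^*$ and the following conditions.
\begin{itemize}
\item[(C1)] For fixed parameters, $O_j(z)=\int_{H_j^2}\Phi_j(zh)\theta_j(h)\,dh$ and $O_j^*(z)=\int_{H_j^2}\Psi_j(zh)\theta_j^*(h)\,dh$ for some Schwartz functions $\Phi_j$ and $\Psi_j$.
\item[(C2)] $O_j(d_{\alpha_j}(z^*))=O_{j-1}^*(z^*)$ whenever both points are regular.
\item[(C3)] Let $1\le j<n$. For fixed parameters and each $y_\lambda$, there is a $\xi$ in the Kirillov model of $\tau_E$ such that
\begin{align*}
\xi(\beta)&=\chi_2(\Nm_K\beta)\,|\beta|_E^{1/2}\,O_j(y_\lambda,1,\beta),\\
(\bw\xi)(\beta)&=|\det a|\,\chi_2(\Nm_K\beta)\,|\beta|_E^{1/2}\,O^*_j(y_\lambda,\beta,1).
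\end{align*}
\end{itemize}
Put $\sigma'=\tilde\sigma\otimes|\det|$. A chain $O'$ for $(\sigma',\chi_1',\chi_2')$ is \emph{dual} to $O$ if (C3) also holds for $j=n$ when we set $O_n^*=O_n'\circ\iota$.
\end{definition}

We regard $O_0$ and $O_0'$ as functions of $\alpha=\diag(\alpha_1,\dots,\alpha_n)$. For a Schwartz function $\Psi$ on $Y_j^*$, put
\[
\cF\Psi(y,x_1,x_2)=\int_{A_j^2}\Psi(y,p_1,p_2)\,\overline\psi(x_1\tp{p_1}+x_2\tp{p_2})\,dp_1\,dp_2.
\]
The operator $\cF$ carries $\theta_j^*(h)\Psi(\cdot\,h)$ to $\theta_j(h)(\cF\Psi)(\cdot\,h)$. For a Schwartz function $\Phi$ on $Y_j$ and $\alpha\in T_j(F)$, define the iterated integral
\[
\cK_j(\Phi,\alpha)=\int_{(N_j\cap H_j\backslash H_j)^2}\theta_j(h)\int_{N_j^2}\Phi\big((n_1\alpha\,\tp{n_2},e_j,e_j)h\big)\,\overline\psi(n_1n_2)\,dn\,dh .
\]
Let $\cK_j'$ be the same integral formed with $\chi_1',\chi_2'$.

\begin{proposition}\label{principalprop}
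Let $\sigma=\pi(\chi_1,\chi_2)$ be a unitary generic principal series, and let $\Phi$ be a Schwartz function on $Y_n$. Define $\Phi'$ by $\Phi=\cF(\Phi'\circ\iota)$. Then there are dual chains with $\Phi_n=\Phi$, $\Phi_n'=\Phi'$ and
\[
O_0(\alpha)=\cK_n(\Phi,\alpha),\qquad O_0'(\alpha)=\cK_n'(\Phi',\alpha).
\]
If all the data are unramified and the parameters are units, then all the Schwartz functions in {\rm (C1)} may be taken to be the characteristic functions of the integral points.
\end{proposition}

\begin{proof}
Given $\Phi_j$ and $\alpha_j$, restrict $\Phi_j$ to the closed smooth subvariety \eqref{induceeqn}. Let $\Psi_{j-1}$ be a descent of this restriction, and put $\Phi_{j-1}=\cF\Psi_{j-1}$. Do the same for $\Phi'$, and set $\Psi_n=\Phi'\circ\iota$. Conditions (C1) and (C2) hold by \eqref{thetaeqn}. In the unramified case we may take $\Xi$ in \eqref{descenteqn} to be the characteristic function of the integral points. This proves the last assertion.

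For (C3), restrict $\Phi_j$ and $\Psi_j$ to the points above the closed orbit of $y_\lambda$, and descend them to the fibre $E^2$. By the equivariance of $\cF$ we may choose these descents $\varphi$ and $\varphi^*$ so that $\varphi=\cF\varphi^*$. The self-dual measure for the trace form is $|\det a|^{1/2}dx$, so $\varphi^\sharp(p_2,p_1)=|\det a|\varphi^*(p_1,p_2)$. On the stabiliser we have
\[
\theta_j(t,t^{-1})=\theta_j^*(t,t^{-1})=\chi_1\chi_2^{-1}(\Nm_Kt).
\]
So (C3) is \eqref{weileqn} with $\mu_i=\chi_i\circ\Nm_K$. These principal series are irreducible, because the exponents of the $\chi_i$ lie in $(-\frac12,\frac12)$.

Next we check that $\cK_j$ converges. The inner integral is taken over a closed orbit. Write $h_i=t_ik_i$ with $t_i$ diagonal and $k_i$ in the maximal compact subgroup. The inner integral is bounded by a power of $\|t_1\|\|t_2\|$, and the same power works for all derivatives of $\Phi$. By invariance, or by integration by parts, it decreases rapidly as any simple root of $t_i$ becomes large. It also decreases rapidly as the last entry of $t_i$ becomes large, and as $\det(t_1t_2)\to0$. So it is rapidly decreasing on $T_j^2$.

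It remains to prove that $\cK_j(\Phi_j,\alpha)=\cK_{j-1}(\Phi_{j-1},\bar\alpha)$, where $\alpha=\diag(\bar\alpha,\alpha_j)$. Write $n_i=u(r_i)u(p_i)\bar n_i$ with $r_i\in B_{j-1}$, $p_i\in A_{j-1}$ and $\bar n_i\in N_{j-1}$. Then $\psi(n_i)=\psi(e_{j-1}\tp{p_i})\psi(\bar n_i)$, and
\[
(n_1\alpha\,\tp{n_2},e_j,e_j)=d_{\alpha_j}(\bar n_1\bar\alpha\,\tp{\bar n_2},p_1,p_2)\,u(r)^{-1},\qquad u(r)=(u(r_1),u(r_2)).
\]
Insert \eqref{descenteqn}, and let $\Omega(m,h)$ be the integrand of the outer integral of $\cK_{j-1}(\cF\Xi(\cdot,h),\bar\alpha)$ at $m\in H_{j-1}^2$. We obtain
\begin{align*}
\cK_j(\Phi_j,\alpha)&=\int_{(N_j\cap H_j\backslash H_j)^2}\int_{B_{j-1}^2}\int_{H_{j-1}^2}\Omega(m,m^{-1}u(r)h)\,dm\,dr\,dh\\
&=\int_{(N_{j-1}\cap H_{j-1}\backslash H_{j-1})^2}\int_{H_j^2}\Omega(m,h)\,dh\,dm=\cK_{j-1}(\Phi_{j-1},\bar\alpha).
\end{align*}
The first equality rearranges the absolutely convergent inner integral for fixed $h$. The second is justified by the rapid decrease of $\Omega$ in both variables.
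\end{proof}

\section{The auxiliary places}\label{secaux}

Now let $F$ be $p$-adic and let $\psi$ have conductor $\cO$. Let $\sigma$ be any irreducible generic representation with unramified central character $\omega=|\cdot|^{2e}$, and take $\chi_1=\chi_2=|\cdot|^e$. Write $\theta_{j,\chi_1}(h)=|\det h_A|^{\ea_j}|\det h_B|^{\eb_j}$. Then
\begin{equation}\label{expeqn}
\begin{gathered}
\ea_j+\eb_j=n-j+e,\qquad (\ea_{j-1}-1,\eb_{j-1})=(\eb_j,\ea_j),\\
\ea_j=(n-j+1)/2\quad\text{for odd }j.
\end{gathered}
\end{equation}
For $\sigma'$ we have $e'=1-e$, and $(\ea_n',\eb_n')=(1-\ea_n,-\eb_n)$.

Let $\cT=T_n(F)/T_n(\cO)$, and let $\cC\subset\cT$ be the cone $|t_1|<\dots<|t_n|$. Put $r=\lceil j/2\rceil$. We call a regular point of $Y_j$ or $Y_j^*$ \emph{ordered} if $E=F^r$ and $|\lambda_1|<\dots<|\lambda_r|\le1$, the last inequality being strict for even $j$. For odd $j$ this forces $\lambda_r=1$. To an ordered $z\in Y_j$ and parameters $\alpha_i$ we attach $t(z)\in\cT$ by
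\[
t_i=\lambda_i\beta_i,\quad t_{j+1-i}=\beta_i\quad(i\le r),\qquad t_i=\alpha_i\quad(i>j).
\]
For an ordered $z\in Y_j^*$ we use $\beta_i^{-1}$ in place of $\beta_i$.

\begin{lemma}\label{newtonlemma}
Let $t\in\cC$ and $z=d_{\alpha_j}(z^*)$. Then $z$ is ordered with $t(z)=t$ if and only if $z^*$ is ordered with $t(z^*)=t$. Every ordered $z\in Y_j$ with $t(z)=t$ satisfies $|\Tr\beta|=|t_j|$ and $|\Tr\lambda\beta|=|t_r|$.
\end{lemma}

\begin{proof}
The last assertion is clear. Consider a rational function $\sum_ic_i/(X-x_i)$ in which $|x_i|$ and $|c_i|$ increase strictly and $|c_i/x_i|$ decreases strictly. We allow the first pole to be $0$. On the annulus $|x_i|<|X|<|x_{i+1}|$, its Laurent series is dominated by the terms of degrees $-1$ and $0$. Their coefficients have absolute values $|c_i|$ and $|c_{i+1}/x_{i+1}|$. So the annulus contains exactly one zero. This zero is rational over $F$ and has absolute value $|c_ix_{i+1}/c_{i+1}|$, and the derivative there has absolute value $|c_i/X^2|$. By counting, there are no other finite zeros.

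Suppose that $z$ is ordered with $t(z)=t$. Apply this to $Q=\sum_{i\le r}t_i/(\lambda_i-X)$. Its zeros $\lambda_i^*$, $i<r$, satisfy $|\lambda_i^*|=|t_i/t_{j-i}|$. By Lemma \ref{qlemma} they are simple poles of $Q^*$, with residues of absolute value $|t_{j-i}|^{-1}$. For even $j$ there is one more pole, at $1$, with residue of absolute value $|Q(1)|^{-1}=|t_r|^{-1}$. Thus $p_2(Xa^*-s^*)^{-1}\tp{p_1}$ has $\dim A_{j-1}$ distinct poles. It follows that $z^*$ is regular and ordered, and that $t(z^*)=t$.

Conversely, suppose that $z^*$ is ordered with $t(z^*)=t$. The same argument shows that $Q^*$ has zeros $\lambda_i$, $i\le j/2$, with $|\lambda_i|=|t_i/t_{j+1-i}|$. The function $1/(X(1-X)Q^*)$ vanishes at infinity. Its poles are these $\lambda_i$, together with $\lambda_r=1$ for odd $j$. They are simple, and the residue at $\lambda_i$ has absolute value $|t_i|$. So this function is the $Q$ of an ordered point $z_1$ with $t(z_1)=t$ and $\Tr\beta=Q(0)=\alpha_j$. By the first part, the orbit in $Y_{j-1}^*$ corresponding to $z_1$ is regular and has the invariants of $z^*$. Hence $z$ lies in the orbit of $z_1$.
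\end{proof}

For a finitely supported function $M$ on $\cT$ and an unramified character $\mu=(\mu_1,\dots,\mu_n)$, put $\widehat M(\mu)=\sum_tM(t)\mu(t)$. For $1\le j\le 2n-1$ let
\[
\Gamma_j(\mu)=\prod_{\substack{i<l\\ i+l=j+1}}\gamma(0,\sigma\otimes\mu_i\mu_l,\psi)\prod_{2l=j+1}\gamma(\tfrac12,\mu_l,\psi)^2,
\]
where the indices lie in $[1,n]$. Let $\Gamma=\prod_j\Gamma_j$ and
\[
D(\mu)=\prod_{i<l}L(1,\tilde\sigma\otimes\mu_i^{-1}\mu_l^{-1})^{-1}\prod_lL(\tfrac12,\mu_l^{-1})^{-2}.
\]
Each product $D\Gamma_1\cdots\Gamma_j$ is a Laurent polynomial, and $D$ and $D\Gamma$ are symmetric. Put $t'=(t_n^{-1},\dots,t_1^{-1})$, and define $\mu'$ in the same way.

\begin{lemma}\label{conelemma}
Let $M_0=M_1,M_2,\dots,M_{2n}$ be finitely supported in $\cC$, with $\widehat M_{j+1}=\Gamma_j\widehat M_j$ for $j\ge1$. Then there are dual chains, supported on ordered points and on finitely many values of $t(z)\in\cC$, such that
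\[
O_0(t)=\delta^{1/2}(t)M_1(t),\qquad O_0'(t')=\delta^{1/2}(t')M_{2n}(t).
\]
\end{lemma}

\begin{proof}
Define
\[
\rho_j(t)=\prod_{2l=j+1}|t_l|^{\ea_j}\prod_{(j+1)/2<l\le j}|t_l|^{\ea_j+\eb_j},\qquad \rho_j^*(t)=\rho_j(t)\prod_{j/2<l\le j}|t_l|^{-1}.
\]
On ordered points, with $t=t(z)$, set
\begin{align*}
O_j(z)&=|\det a|^{\ea_j}|\det d|^{\eb_j}\,\delta^{1/2}(t)\,\rho_j(t)^{-1}M_j(t),\\
O_j^*(z)&=|\det a|^{\ea_j-1}|\det d|^{\eb_j}\,\delta^{1/2}(t)\,\rho_j^*(t)^{-1}M_{j+1}(t),
\end{align*}
and set both equal to zero elsewhere. Define $O'$ by the same formulas, using $e'$ and the functions $M_j'(t')=M_{2n+1-j}(t)$, $M_0'=M_1'$. The factors attached to $\sigma'$ satisfy $\Gamma'_j(\mu')=\Gamma_{2n-j}(\mu)^{-1}$. So the $M_j'$ satisfy the hypothesis for $\sigma'$, and the verifications below apply to $O'$ as well.

These functions have the correct equivariance, are locally constant, and have compact support modulo the free action of $H_j^2$. This gives (C1). By \eqref{expeqn},
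\[
\rho_j/\rho_{j-1}^*=|t_j|^{\ea_j+\eb_j}|t_r|^{-\eb_j}.
\]
By \eqref{deteqn} and Lemma \ref{newtonlemma},
\[
|\det a^*|^{\eb_j}|\det d^*|^{\ea_j}=|\det a|^{\ea_j}|\det d|^{\eb_j}\,|t_r|^{\eb_j}|t_j|^{-\ea_j-\eb_j}.
\]
Together these give (C2).

We verify (C3) for $1\le j\le n$. We may assume that $\lambda$ is ordered. Write $\xi=|\Nm_K\beta|^e\xi^0$, which replaces $\sigma$ by its twist $\sigma^0$ with trivial central character. Up to a common constant, the functions which should be $\xi^0$ and $\bw\xi^0$ are $\kappa M_j$ and $\kappa M_{j+1}$, where
\[
\kappa(t)=\delta^{1/2}(t)\rho_j(t)^{-1}\prod_{j/2<l\le j}|t_l|^{1/2}.
\]
The first is evaluated at $t_{j+1-i}=\beta_i$, and the second at $t_{j+1-i}=\beta_i^{-1}$. The first has compact support, so it lies in the Kirillov model. In each coordinate of $K$, the action of $\bw$ is determined by the local functional equation \cite{JL70}
\[
\int(\bw\xi^0)(x^{-1})\nu(x)\,d^\times x=\gamma(\tfrac12,\sigma^0\otimes\nu,\psi)\int\xi^0(x)\nu(x)\,d^\times x .
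\]
In the extra coordinate the factor is $\gamma(\frac12,\nu,\psi)^2$. Varying $\beta_i$ multiplies $t_i$ and $t_l$, where $l=j+1-i$, by a common scalar $x$. By \eqref{expeqn} this multiplies $\kappa$ by $|x|^{1/2-e}$ if $i<l$, and leaves $\kappa$ unchanged if $i=l$. After division by $\kappa$, therefore, $\bw$ acts by the multipliers $\gamma(0,\sigma\otimes\mu_i\mu_l,\psi)$ and $\gamma(\frac12,\mu_l,\psi)^2$. Their product is $\Gamma_j(\mu)$, which proves (C3).

Finally, \eqref{iotaeqn} gives $t(\iota z)=t(z)'$ for $z\in Y_n^*$. We also have $\delta(t')=\delta(t)$ and $\rho_n'(t')|\det\Lambda|^{1-e}=\rho_n^*(t)$. With \eqref{iotaeqn} these show that $O_n'\circ\iota=O_n^*$.
\end{proof}

For $f\in C_c^\infty(G)$, the Kloosterman integral of $f$ is
\[
I_f(\alpha)=\int_{N^2}f(n_1\alpha\,\tp{n_2})\,\overline\psi(n_1n_2)\,dn .
\]
Call $f$ \emph{regular} if it has the same image as a function supported on the big cell $NT_n\tp{N}$ in the corresponding twisted coinvariants of $N^2$. The orbital integrals of such an $f$ vanish on all the other Bruhat cells. For any place $v$ we write
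\[
\gamma_v(s)=\gamma(2s,\wedge^2\pi_v\otimes\sigma_v,\psi_v)\,\gamma(s+\tfrac12,\pi_v,\psi_v)^2 .
\]

\begin{proposition}\label{auxprop}
Let $\pi_v$ be unramified, and let $W$ and $W'$ be the normalised spherical Whittaker functions of $\pi_v$ and $\tilde\pi_v$. There are regular right $\bK$-invariant functions $f,f'$ and dual chains as in Lemma \ref{conelemma} such that $O_0=I_f$, $O_0'=I_{f'}$ and
\[
\int_Gf'W'|\det|^{-s}=\gamma_v(s)\int_GfW|\det|^{s}\not\equiv0 .
\]
\end{proposition}

\begin{proof}
Let $N^2$ act through the character which is trivial on the first factor and generic on the second. Off the big cell this character is non-trivial on every stabiliser. Indeed, for a Weyl element $w\ne1$, the group $\tp{N}\cap w^{-1}Nw$ contains a negative simple root subgroup. By \cite{BZ76}, the function $1_\bK$ therefore has the same image in these coinvariants as a function $f^0$ with compact support in the big cell. In particular
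\[
U(t)=\delta^{-1/2}(t)\int_{N^2}1_\bK(n_1t\,\tp{n_2})\,\overline\psi(n_2)\,dn
\]
has finite support in $\cT$. The pinned outer automorphism of $G$ shows that $U(t')=U(t)$.

The relation between $1_\bK$ and $f^0$ involves finitely many elements of $N$. For $x$ deep in $\cC$, the character $n\mapsto\psi(xnx^{-1})$ is trivial on any given compact subgroup of $N$. So $1_{x\bK}$ is regular, and
\[
I_{1_{x\bK}}(\alpha)=\delta^{1/2}(x\alpha)\,U(x^{-1}\alpha).
\]
Let $x_0$ be deep in $\cC$. Define $c$ and $c'$ by $\widehat c(\mu)=\mu(x_0)D(\mu)$ and $\widehat{c'}(\mu')=\mu(x_0)D(\mu)\Gamma(\mu)$, and put
\[
f=\sum_xc(x)\delta^{-1/2}(x)1_{x\bK},\qquad f'=\sum_xc'(x)\delta^{-1/2}(x)1_{x\bK}.
\]
Take $M_1=c*U$. All the resulting $M_j$ have finite support within a bounded distance of $x_0$. So Lemma \ref{conelemma} applies, and it gives $O_0=I_f$ and $O_0'=I_{f'}$.

Now let $\mu$ be the Satake parameter of $\pi_v\otimes|\det|^s$. Since $D$ and $D\Gamma$ are symmetric, the formulas of Casselman--Shalika and Weyl give
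\[
\int fW|\det|^s=D(\mu)s_{x_0}(\mu),\qquad \int f'W'|\det|^{-s}=\Gamma(\mu)D(\mu)s_{x_0}(\mu).
\]
Here $s_{x_0}$ is the Schur polynomial, $\Gamma(\mu)=\gamma_v(s)$, and $D(\mu)$ is not identically zero in $s$. Extend $x\mapsto s_x(\mu)$ to $\cT$ by Weyl's formula. In each coordinate it satisfies a linear recurrence with non-zero characteristic roots, and it takes the value $1$ at the identity. It therefore cannot vanish on a translate of $\cC$, and we may choose $x_0$ with $s_{x_0}(\mu)\ne0$.
\end{proof}

\section{The global argument}\label{secglobal}

We assume the hypotheses of Theorem \ref{generalthm}. Choose $\psi$ unramified at the finitely many places where $\sigma_v$ is not a principal series. Let $S$ consist of the infinite places and the places where $\pi$, $\omega$ or $\psi$ is ramified. By (H), $\sigma_v$ is a principal series for $v\in S$. Let $T$ be a finite non-empty set of places, disjoint from $S$, such that $\sigma$ is unramified outside $S\cup T$.

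For $v\notin T$ write $\sigma_v=\pi(\chi_{1,v},\chi_{2,v})$. For $v\in T$ take $\chi_{1,v}=\chi_{2,v}$ as in Section \ref{secaux}. The quasi-characters $\chi_i=\prod_v\chi_{i,v}$ of $\A^\times$ have polynomial growth. They need not be trivial on $k^\times$, but $\chi_1\chi_2=\omega$ is.

The next two subsections apply equally when $\sigma$ is replaced by an isobaric sum $\eta_1\boxplus\eta_2$ of unitary Hecke characters with $\eta_1\eta_2=\omega$. We then keep the same $S$ and choose $T$ accordingly.

\subsection{A summation formula}
For $v\in T$ take the dual chains of Proposition \ref{auxprop}. For $v\notin T$ take the dual chains which Proposition \ref{principalprop} attaches to Schwartz functions $\Phi_v$, almost all of them unramified. We denote the products over all places by $O_j$, $O_j^*$ and $O_j'$.

\begin{proposition}\label{sumprop}
As iterated sums over $k^\times$,
\[
\sum_{\alpha_n}\cdots\sum_{\alpha_1}O_0(\alpha)=\sum_{\alpha_n}\cdots\sum_{\alpha_1}O_0'(\alpha).
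\]
\end{proposition}

\begin{proof}
Fix $\alpha_{j+1},\dots,\alpha_n\in k^\times$. Let $\Sigma_j$ be the sum of $O_j(z)$ over symmetric representatives $z$ of the regular orbits in $Y_j(k)$. Define $\Sigma_j^*$ and $\Sigma_j'$ likewise. Since $\theta_j(h,h)=1$ for $h\in H_j(k)$, these sums do not depend on the representatives, by Lemma \ref{orbitlemma}. They converge absolutely by (C1) and Lemma \ref{convlemma}.

We first show that $\Sigma_j=\Sigma_j^*$ for $1\le j\le n$. Fix $(E,\lambda)$ over $k$. The field factors of $K$ have degree at most $n/2$. So the local representations $\tau_E$ are the components of a representation as in Lemma \ref{vorlemma}. Let $\xi$ be the product of the vectors given by (C3). Almost all of them are the normalised spherical vector, since at almost all places the descent to $E_v^2$ is the characteristic function of the integral points. The values of $O_j$ and $O_j^*$ at the points \eqref{symmeqn} are
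\[
\chi_2(\Nm_K\beta)O_j(y_\lambda,1,\beta)=\xi(\beta),\qquad \chi_2(\Nm_K\beta)O^*_j(y_\lambda,\beta,1)=(\bw\xi)(\beta),
\]
by the product formula. At a place of $T$, both $\xi_v$ and $\bw\xi_v$ have compact support. Apply Lemma \ref{vorlemma} and sum over $(E,\lambda)$.

Next we show that $\Sigma_j=\sum_{\alpha_j}\Sigma_{j-1}^*$. Apply Lemma \ref{newtonlemma} at a place of $T$. It shows that every orbit which contributes to $\Sigma_j$ has $x_1y\,\tp{x_2}\neq0$. It also shows that every orbit which contributes to either side corresponds, under \eqref{induceeqn}, to a regular orbit on the other side. Since $d_{\alpha_j}$ preserves symmetric points, the terms agree by (C2).

The same two identities hold for $O'$. Finally $\iota$ preserves symmetric points, so $\Sigma_n=\Sigma_n^*=\Sigma_n'$. The proposition follows.
\end{proof}

\subsection{Isolating $\pi$}
Put $\cL(s)=L(2s,\wedge^2\pi\otimes\sigma)L(s+\frac12,\pi)^2$ and $\cL'(s)=L(1-2s,\wedge^2\tilde\pi\otimes\tilde\sigma)L(\frac12-s,\tilde\pi)^2$. A set of places in a superscript means that those Euler factors are omitted. Let $W_1,W_2$ be $\bK$-finite Whittaker functions of $\pi_S$, and let $\phi_1,\phi_2$ be factorisable Schwartz functions on $A_n(k_S)$. Put
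\[
Z_S(s)=\prod_{i=1,2}Z(s,W_i,\phi_i,\chi_{i,S}),\qquad Z_S'(s)=\prod_{i=1,2}Z(-s,W_i',\widehat\phi_i,\chi'_{i,S}).
\]
Here $\widehat\phi(p)=\int\phi(x)\psi(x\,\tp{p})\,dx$ and $W'(g)=W(w_ng^\iota)$, where $w_n$ is the antidiagonal matrix with alternating signs.

\begin{proposition}\label{crudeprop}
The functions $\cL^{S\cup T}$ and $\cL'^{\,S\cup T}$ are meromorphic on $\C$, and
\begin{equation}\label{crudeeqn}
\cL^{S\cup T}(s)\,Z_S(s)=\cL'^{\,S\cup T}(s)\,Z_S'(s)\prod_{v\in T}\gamma_v(s).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Poincar\'e series.} For $v\notin T$ choose bi-$\bK$-finite $f_{1,v},f_{2,v}\in C_c^\infty(G(k_v))$. Outside $S$ let them be spherical, almost all equal to $1_{\bK_v}$, and let $\phi_{i,v}$ be unramified. Take
\[
\Phi_v(y,x_1,x_2)=\phi_{1,v}(x_1)\phi_{2,v}(x_2)\int_Gf_{1,v}(yg^\iota)f_{2,v}(g)\,dg.
\]
Then $\Phi_v'$ is obtained in the same way from $f_{i,v}^\iota$ and $\widehat\phi_{i,v}$. Put
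\[
p_{i,v}(g)=\int_{N\cap H_n\backslash H_n}\phi_{i,v}(e_nh)\,\theta_{n,\chi_{i,v}}(h)\int_Nf_{i,v}(h^{-1}ng)\,\overline\psi(n)\,dn\,dh .
\]
For $v\in T$ put $p_{1,v}(g)=\int_Nf(ng)\overline\psi(n)\,dn$, with $f$ from Proposition \ref{auxprop}, and define $p_{2,v}$ in the same way from $1_{\bK_v}$. Let $p_i=\prod_vp_{i,v}$ and
\[
P_i(g)=\sum_{\gamma\in N(k)\backslash G(k)}p_i(\gamma g).
\]
Define $P_i'$ from the dual data. We claim that
\begin{equation}\label{boundeqn}
P_i(g)\ll_A|\det g|^{-A}\quad\text{for all large }A,
\end{equation}
even with absolute values inside the sum and the $h$-integrals.

Write $g=ntk$ and $h=t_0k_0$. Since the $f_{i,v}$ have compact support, $t_0^{-1}t$ stays in a compact set. The $N$-integral is $\delta(t_0)$ times a Schwartz function of the simple roots of $t_0$. So $p_i(g)$ is bounded by a power of $\|t\|$ times a Schwartz function of $(t_1/t_2,\dots,t_{n-1}/t_n,t_n)\in\A^n$. As $\det t$ is a product of positive powers of these coordinates, we get $p_i(g)\ll\|t\|^{-B}|\det g|^{-A}$ for every $B$ and all $A\ge A(B)$. The cosets $\gamma$ for which the torus part of $\gamma g$ has height at most $X$ have representatives which differ by rational elements of height $O(X^C)$. Their number is therefore polynomial in $X$, uniformly in $g$. This proves \eqref{boundeqn}.

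\emph{Step 2: the Kuznetsov formula.} Write $[G]=G(k)\backslash G(\A)$. By \eqref{boundeqn}, the integral $\int_{[G]}P_1P_2^\iota$ converges and may be unfolded over $N(k)\backslash G(k)/\tp{N}(k)$. Only the big cell contributes, since $f$ is regular at the places of $T$. The term of $\alpha\in T_n(k)$ is
\[
\prod_v\int_{G(k_v)}p_{1,v}(\alpha g)p_{2,v}(g^\iota)\,dg=\prod_{v\notin T}\cK_n(\Phi_v,\alpha)\prod_{v\in T}I_f(\alpha)=O_0(\alpha).
\]
The sum over $\alpha$ converges absolutely. Hence Proposition \ref{sumprop} says that
\begin{equation}\label{kuzeqn}
\int_{[G]}P_1\,P_2^\iota=\int_{[G]}(P_1')^\iota\,P_2' .
\end{equation}

\emph{Step 3: projection.} Write $[G]=[G]^1\times\R_{>0}$, and let $z_r$ be the central element of $\R_{>0}$ with $|\det z_r|=r$. After a shift of $s$ we may assume that $\pi$ is trivial on $\R_{>0}$. Translating $f_1$ by $z_r$ translates $P_1$ and $(P_1')^\iota$ in the same way. Likewise, a spherical Hecke operator outside $S\cup T$ applied to $f_1$ acts in the same way on $P_1$ and $(P_1')^\iota$.

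For each $r$, the two sides of \eqref{kuzeqn} thus define finite complex measures on the spectrum of the commutative $C^*$-algebra which these Hecke operators generate on $L^2([G]^1)$. The two measures are equal, so their atoms are equal. By the classification theorem of Jacquet and Shalika \cite{JS81}, the joint eigenspace with the eigenvalues of $\overline\pi$ is contained in $\overline\pi$. So \eqref{kuzeqn} remains true when $P_1(z_r\,\cdot)$ and $(P_1')^\iota(z_r\,\cdot)$ are projected onto $\overline\pi$ on each slice $[G]^1z$.

Call the common value $B(r)$. By \eqref{boundeqn}, the left side is $O(r^{-A})$ and the right side is $O(r^A)$ for all large $A$. Therefore $\int_0^\infty B(r)r^s\,d^\times r$ is entire. For ${\rm Re}(s)\gg0$ it equals
\[
\sum_\varphi\int_{[G]}P_1\,\varphi\,|\det|^s\int_{[G]}P_2\,\overline\varphi^{\,\iota}\,|\det|^s,
\]
where $\varphi$ runs over an orthonormal basis of $\pi$ adapted to the $\bK$-types. The sum is finite, and $\overline\varphi^{\,\iota}\in\pi$. For ${\rm Re}(s)\ll0$ it equals the same expression with $P_i'$, $\varphi^\iota$, $\overline\varphi$ and $-s$ in place of $P_i$, $\varphi$, $\overline\varphi^{\,\iota}$ and $s$.

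Now take $f_{i,v}=1_{\bK_v}$ outside $S\cup T$, and unfold. By Proposition \ref{bfprop}(2), the places outside $S\cup T$ give $\cL^{S\cup T}(s)$ and $\cL'^{\,S\cup T}(s)$. The places in $T$ give the two integrals of Proposition \ref{auxprop}. The places in $S$ give $Z_S$ and $Z_S'$, regarded as bilinear in $(W_1,W_2)$. Both are evaluated at the same tensor
\[
\sum_\varphi\pi_S(f_1|\det|^s)W_\varphi\otimes\pi_S(f_2|\det|^s)W_{\overline\varphi^{\,\iota}} .
\]
Let $V\subset\pi_S$ be a finite sum of $\bK$-isotypic spaces. Since $\pi_S$ is irreducible, finitely many choices of $(f_1,f_2)$ give tensors in $V\otimes V$ which are entire in $s$ and form a basis at $s=0$. Inverting this matrix of entire functions shows that, for every fixed $(W_1,W_2)$, both sides of \eqref{crudeeqn} are meromorphic and equal. By Proposition \ref{bfprop}(1) we may choose $Z_S\not\equiv0$, and we may choose $Z_S'\not\equiv0$. So the two partial $L$-functions are meromorphic.
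\end{proof}

\subsection{The local factors at $S$}

\begin{proof}[Proofs of Theorems \ref{generalthm} and \ref{mainthm}]
We claim that
\begin{equation}\label{localeqn}
Z_S'(s)=Z_S(s)\prod_{v\in S}\gamma_v(s)
\end{equation}
for every quasi-character $\chi_{1,S}$ of $k_S^\times$. Here $\chi_{2,S}=\omega_S\chi_{1,S}^{-1}$, and $\gamma_v$ is formed with the parameter $\chi_{1,v}\oplus\chi_{2,v}$.

Suppose first that $\chi_{1,S}$ is the restriction of a unitary Hecke character $\eta_1$. Apply Proposition \ref{crudeprop} to $\eta_1\boxplus\omega\eta_1^{-1}$, with a suitable set $T$. For this representation, Theorem \ref{abelianthm} and the functional equation of $L(s,\pi)$ \cite{GJ72} give
\begin{equation}\label{partialeqn}
\cL^{S\cup T}(s)=\cL'^{\,S\cup T}(s)\prod_{v\in S\cup T}\gamma_v(s).
\end{equation}
Comparing this with \eqref{crudeeqn} proves \eqref{localeqn} for such $\chi_{1,S}$.

The group $k_S^\times$ injects into $\A^\times/k^\times$. Hence these restrictions are dense in its unitary dual. By Proposition \ref{bfprop}(1), both sides of \eqref{localeqn} are meromorphic in $(s,\chi_{1,S})$, and they can be specialised at any $\chi_{1,S}$. This proves the claim.

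We return to the cuspidal $\sigma$, and choose data with $Z_S\not\equiv0$. Equations \eqref{crudeeqn} and \eqref{localeqn} give \eqref{partialeqn} for $\sigma$. Divide by the square of the functional equation of $L(s+\frac12,\pi)$, and replace $2s$ by $s$. This gives the meromorphic continuation and \eqref{maineqn}, and proves Theorem \ref{generalthm}. If $n\le9$, then $\lfloor n/2\rfloor\le4$, so Theorem \ref{mainthm} follows from Proposition \ref{bcprop}.
\end{proof}

\end{document}
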